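\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}

\title[Affine equations and weak approximation]
{Affine equations and weak approximation over function fields with finite constant field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a field of transcendence degree $n\geq 1$ over $\FF_p$. We prove an affine version of Lang's theorem. If $p\geq 2d$, then $O_n(d^{n+2})$ variables suffice for a polynomial of degree $d$ with nonsingular leading form to have a zero over $K$, and there is a similar statement for systems. We deduce that $O_n(d^{n+4})$ variables suffice for weak approximation on smooth hypersurfaces, with polynomial bounds also for complete intersections of any fixed codimension. One more factor of $d$ covers all $p>d$, and general equations are covered in every characteristic. Nothing is assumed about the size of the constant field.

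Appendix A contains a version of Dade's lemma in a bounded range of degrees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a field of transcendence degree $n\geq 1$ over $\FF_p$. By Lang's theorem \cite{Lang}, forms over $K$ of degrees $e_1,\ldots,e_s$ in more than $\sum e_a^{n+1}$ variables have a nontrivial common zero. The proof does not say where this zero lies. All the zeros might be contained in a prescribed hyperplane, so the theorem gives no solution of an affine equation such as $F(x)=1$.

One would like to know much more. A smooth $K$-variety $X$ satisfies \emph{weak approximation} if $X(K)$ is dense in $\prod_{v\in\Sigma}X(K_v)$ for every finite set $\Sigma$ of inequivalent nontrivial absolute values of $K$. Over a global field, Colliot-Th\'el\`ene's conjecture \cite{CT} leads one to expect this for smooth Fano complete intersections of dimension at least $3$. For any $n$, one can ask whether a number of variables that is polynomial in the degree, as in Lang's theorem, is enough to solve affine equations and to have weak approximation.

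We answer this question affirmatively when $p$ exceeds the degree, and for general equations when $p$ is arbitrary. The \emph{rank} $\rk F$ of a form $F$ in $N$ variables is the codimension of $\{\nabla F=0\}$ in $\mathbb{A}^N$. It is infinite for a nonzero linear form. Fix $d\geq 2$ and put
\[
c_n=2^{n+2}+3n,\qquad \theta=\frac{p-1}{p-d+1}\quad(\text{for } p>d).
\]
Then $1\leq\theta\leq d/2$, and $\theta\leq 2$ if $p\geq 2d$. In the two theorems below, a tuple of forms is \emph{general} if it lies in a certain dense Zariski open subset of the space of all tuples. This subset is defined over $\FF_p$ and depends only on $p$, $n$, $N$ and the degrees.

\begin{thm}\label{thm:affine}
Let $P_1,\ldots,P_s\in K[x_1,\ldots,x_N]$ have degrees $1\leq e_a\leq d$, and put $C=\sum e_a^{n+1}$. The $P_a$ have a common zero in $K^N$ in each of the following cases.
\begin{enumerate}
\item $p>d$, and every nontrivial $\bar K$-linear combination of leading forms of equal degree has rank at least $2c_n\theta dC$.
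\item $p$ is arbitrary, $N\geq 2c_ndC$, and the leading forms are general.
\end{enumerate}
\end{thm}

For example, over a global function field of characteristic at least $2d$, a nonsingular form of degree $d$ in at least $44d^3$ variables represents every element. For one equation and fixed $n$, the bound in (1) is within a factor $O(\theta d)$ of the best possible (Remark \ref{rem:sharp}).

\begin{thm}\label{thm:wa}
Let $X\subset\PP^{N-1}_K$ be a smooth complete intersection of $r$ hypersurfaces of degree at most $d$, and put $E=r\binom{d+2r}{2r}$. Then $X$ satisfies weak approximation, and $X(K)$ is Zariski dense, in each of the following cases.
\begin{enumerate}
\item $p>d$ and $N\geq 2c_n\theta Ed^{n+2}$.
\item $p$ is arbitrary, $N\geq 2c_nEd^{n+2}$, and the equations of $X$ are general.
\end{enumerate}
\end{thm}

For a hypersurface, the bound in (1) is $c_n\theta(d+1)(d+2)d^{n+2}$. We do not reach Lang's exponent $n+1$, and for $p\leq d$ we do not treat all smooth $X$.

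Most earlier work concerns $K=\FF_q(t)$. Lee \cite{Lee} carried Birch's circle method over to this field for $p>d$, with more than $(d-1)2^d$ variables. Browning and Vishe \cite{BV} proved weak approximation for smooth cubics in at least $13$ variables when $p>3$.

Hase-Liu \cite{HL} recently obtained Birch's asymptotic formula for smooth hypersurfaces over $\FF_q(t)$ with $N>2d(d-1)$. He assumes $p>d$ and a lower bound on $q$, which in particular forces $q>(d-1)^2$. In that setting his number of variables is smaller than ours.

Over more general fields, Bik, Draisma and Snowden \cite{BDS} prove Zariski density for equations of sufficiently high strength by refining Brauer's method, which does not give bounds polynomial in $d$. The geometry of spaces of solutions in polynomials of several variables is studied in \cite{BY} and \cite{Mishra}, for hypersurfaces with constant coefficients.

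Our proof uses no exponential sums. The solutions of bounded height of a homogeneous system form a subset of an $\FF_p$-vector space, and Lang's theorem comes from an upper bound for the degree of its indicator function. We show that this upper bound is asymptotically attained. If an affine system had no solution, the solutions of its homogenization would satisfy one more linear equation over $K$. The indicator function would then have too large a degree.

The leading term of the indicator function lies in a truncated polynomial ring, where it is killed by the equations. For a single equation we study this ring in Section \ref{sec:trunc}, using Jordan blocks as Han and Monsky do \cite{HM}. Dade's lemma \cite{Dade}, in the form proved in Appendix \ref{app}, then handles a bounded number of equations. In low degrees their annihilator is generated by the element that occurs in Fedder's criterion \cite{Fedder}, whose relation to counting points is explained in \cite{Knutson}.

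The number of equations over $\FF_p$ grows with the height. We therefore degenerate them, by a concave weight, to a system in which each variable occurs in boundedly many equations. For $n=1$, such a weight is applied to Jacobian equations in \cite{HL}. The degenerate system is analyzed in Section \ref{sec:lattice}, and the two theorems are proved in Sections \ref{sec:affine} and \ref{sec:wa}. A reader who accepts Proposition \ref{prop:lattice} can see the whole arithmetic argument in Section \ref{sec:affine}.

\section{Forms in truncated polynomial rings}\label{sec:trunc}

Throughout, $k$ is an algebraically closed field of characteristic $p$. The \emph{truncated ring} in the variables $x_1,\ldots,x_N$ is
\[
R=k[x_1,\ldots,x_N]/(x_1^p,\ldots,x_N^p).
\]
It is graded and does not depend on the choice of linear coordinates.

\subsection{Blocks}

Give $z$ a positive degree. A finite-dimensional graded $k[z]/(z^p)$-module is a direct sum of \emph{blocks}. A block has a homogeneous basis $v,zv,\ldots,z^{a-1}v$ with $z^av=0$. We call it \emph{short} if $a<p$. Its \emph{centre} is the mean of the degrees of these vectors. The last vectors of the short blocks form a basis of $\ker z/\im z^{p-1}$, and their first vectors form a basis of $\ker z^{p-1}/\im z$. On a tensor product, $z$ acts as $z\otimes1+1\otimes z$. The following Clebsch--Gordan rule is standard.

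\begin{lem}\label{lem:tensor}
A tensor product of blocks has no short block unless all the factors are short. The centre of each of its short blocks is the sum of the centres of the factors.
\end{lem}

\begin{proof}
The ring $k[u,v]/(u^p,v^a)$, $a\leq p$, is free over $k[u+v]/(u+v)^p$. This proves the first claim.

Let $B_a$ be the block of length $a$ and centre $0$, allowing half-integral degrees. For $a<p$ we have $B_2\otimes B_a\cong B_{a+1}\oplus B_{a-1}$, because $(u+v)^a\neq0$ in $k[u,v]/(u^2,v^a)$. By induction, all short blocks of $B_2^{\otimes t}$ have centre $0$. Finally, $B_a\cong\operatorname{Sym}^{a-1}B_2$ is a direct summand of $B_2^{\otimes(a-1)}$ for $a<p$.
\end{proof}

A form $F$ of degree $e\geq1$ satisfies $F^p=0$ in $R$, so we may let $z$ act on $R$ as $F$.

\begin{defn}
We write $h(F)$ for the least degree of a homogeneous $g\in R$ with $Fg=0$ and $g\notin F^{p-1}R$. If there is no such $g$, then $h(F)=\infty$.
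\end{defn}

Thus $h(F)$ is the least degree of the last vector of a short block. We have $h(0)=0$, and $h(F)=\infty$ for a nonzero linear form. The number $h(F)$ is unchanged by linear changes of coordinates, by nonzero scalar factors, and by adding variables that do not occur in $F$.

\begin{lem}\label{lem:semi}
The condition $h(F)\geq D$ is open on $F$. The number $h(F)$ does not increase when $F$ is restricted to a linear subspace, or replaced by its part of highest weight for an integer weighting of the variables.
\end{lem}

\begin{proof}
The condition says that the complexes $R_{\delta-(p-1)e}\to R_\delta\to R_{\delta+e}$ are exact for $\delta<D$, and exactness is open. Each of the two operations replaces $F$ by a limit of scalar multiples of linear transforms of $F$.
\end{proof}

\subsection{Lower bounds for a single form}

\begin{prop}\label{prop:rank}
If $F$ has degree $e$ with $2\leq e<p$, then
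\[
h(F)\geq\frac{p-e+1}{2(e-1)}\rk F.
\]
\end{prop}

\begin{proof}
Put $b=\rk F$. We may assume that $b>0$ and that $h(F)$ is finite. The first step is an analogue of Weyl differencing. Let $B\subset R$ be a short block whose last vector has degree $h(F)$. For the form $F(x')-F(x)$, the module $B\otimes B$ is a direct summand of $R\otimes R$. Its dimension is prime to $p$, so it has a short block. Hence
\[
h\bigl(F(x')-F(x)\bigr)\leq 2h(F).
\]

Put $x'=x+y$ and take the part of lowest degree in $y$, which is $\sum y_i\partial_iF(x)$. Restrict $x$ to a general subspace of dimension $b$. There the partial derivatives have no common nonzero zero. Then restrict $y$ to a general subspace of dimension $b$. We obtain
\[
\Psi=\sum_{l=1}^b y_lG_l(x_1,\ldots,x_b),
\]
where $G_1,\ldots,G_b$ is a regular sequence of forms of degree $e-1$. By Lemma \ref{lem:semi}, it suffices to show that $h(\Psi)\geq b(p-e+1)/(e-1)$.

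Give a monomial of degree $\xi$ in $x$ and degree $j$ in $y$ the bidegree $(\mu,j)$, where $\mu=\xi-(e-1)j$. Then $\Psi$ has bidegree $(0,1)$. Centres will refer to the second grading.

Let $M=k[x,y]/(y_1^p,\ldots,y_b^p)$, with $z$ acting as $\Psi$. Since $k[x]$ is free over $k[G_1,\ldots,G_b]$, the module $M$ is a direct sum of copies of
\[
\bigotimes_{l=1}^b k[G_l,y_l]/(y_l^p),
\]
with nonnegative shifts in $\mu$. The $l$-th factor is the direct sum of blocks of length $p$ generated by the powers of $G_l$, and short blocks generated by $y_l^{a_l}$ for $1\leq a_l\leq p-1$. The latter have $\mu=-(e-1)a_l$ and centre $(a_l+p-1)/2$. By Lemma \ref{lem:tensor}, for each short block of $M$ there is an integer $a$ such that
\begin{equation}\label{eq:blocks}
\mu\geq-(e-1)a,\qquad \text{centre}=\tfrac12\bigl(a+b(p-1)\bigr).
\end{equation}

Let $R'=M/(x_1^p,\ldots,x_b^p)$, and suppose that $\ker\Psi/\im\Psi^{p-1}$ is nonzero on $R'$ in bidegree $(\mu,j)$. For a bigraded module $L$, define a complex $\mathcal{C}(L)$ by
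\[
\mathcal{C}^{2t}(L)=L_{\mu,\,j+tp},\qquad \mathcal{C}^{2t+1}(L)=L_{\mu,\,j+tp+1}\qquad(t\in\ZZ),
\]
with differentials $\Psi$ and $\Psi^{p-1}$ in turn. This is an exact functor of $L$, and $H^0(\mathcal{C}(R'))\neq0$.

The Koszul complex on $x_1^p,\ldots,x_b^p$ is a resolution
\[
0\to M_b\to\cdots\to M_0\to R'\to0,
\]
in which $M_i$ is a sum of copies of $M$ with $\mu$ increased by $ip$. By dimension shifting, $H^i(\mathcal{C}(M_i))\neq0$ for some $0\leq i\leq b$. If $i$ is even, this gives a short block of $M_i$ whose last vector has $y$-degree $j+ip/2$. If $i$ is odd, it gives one whose first vector has $y$-degree $j+ip/2-(p-2)/2$. In both cases the centre is at most $j+ip/2$. So \eqref{eq:blocks} gives
\[
\mu\geq ip-(e-1)a,\qquad 2j-a\geq b(p-1)-ip.
\]
Since $i\leq b$, it follows that
\begin{align*}
\xi+(e-1)j=\mu+2(e-1)j&\geq ip+(e-1)\bigl(b(p-1)-ip\bigr)\\
&\geq (e-1)b(p-1)-(e-2)bp=b(p-e+1).
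\end{align*}
Thus the total degree $\xi+j$ is at least $b(p-e+1)/(e-1)$.
\end{proof}

In small characteristic we use an explicit form instead.

\begin{lem}\label{lem:monomial}
Let $F=\sum_{i=1}^b\lambda_ix_{i1}\cdots x_{ie}$, with all $\lambda_i\neq0$. Then $h(F)\geq b(p-1)$.
\end{lem}

\begin{proof}
We may assume $e\geq2$. The blocks for a single monomial $x_1\cdots x_e$ are generated by the monomials in which some exponent is zero. If the largest exponent is $t$, the block has length $p-t$. Its centre is therefore at least $t+(p-t-1)e/2\geq p-1$. Now apply Lemma \ref{lem:tensor}.
\end{proof}

\subsection{The level of a family of forms}

Let $F$ be a form of degree $e$, and let $x_1,\ldots,x_l$ now be vectors of variables. For a multiset $J$ of $e$ indices, let $F_J$ be the component of $F(x_1+\cdots+x_l)$ whose degree in $x_j$ is the multiplicity of $j$ in $J$. We call the forms $F_J$, for all $l$ and $J$, the \emph{polars} of $F$. They include $F$ itself. Up to renaming the variables there are finitely many.

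\begin{defn}
Let $B>0$. A family $F_1,\ldots,F_s$ of forms of positive degrees has \emph{level at least $B$} if $h(G)\geq B(p-1)$ for every polar $G$ of every nontrivial linear combination of members of equal degree. Over a field that is not algebraically closed, the condition refers to an algebraic closure.
\end{defn}

\begin{lem}\label{lem:level}
Having level at least $B$ is an open condition, defined over $\FF_p$. If $(F_a)_a$ has level at least $B$, then so does the family $(F_{a,J})_{a,J}$ of all its polars in $l$ vectors of variables.
\end{lem}

\begin{proof}
The nontrivial combinations of a given degree are parameterized by a projective space. So the first claim follows from Lemma \ref{lem:semi} and properness.

Let $G$ be a polar of a nontrivial homogeneous combination $\sum\lambda_{a,J}F_{a,J}$. Decompose $G$ by multidegree in all its vectors of variables. The components are polars of the forms $\sum_a\lambda_{a,J}F_a$, where $J$ runs over the multisets for which this combination is nontrivial. One of these components is the part of $G$ of highest weight for a suitable weighting. Lemma \ref{lem:semi} gives $h(G)\geq B(p-1)$.
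\end{proof}

\begin{cor}\label{cor:level}
Let $B$ be a positive integer. A family of $s$ forms of positive degrees at most $d$ in $N$ variables has level at least $B$ in each of the following cases.
\begin{enumerate}
\item $p>d$, and every nontrivial combination of members of equal degree has rank at least $2\theta(d-1)B$.
\item $N\geq d(B+s)$, and the family lies in a suitable dense open set.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The restriction of a polar of $F$ to the diagonal is $F$ times a multinomial coefficient, which is nonzero since $p>d$. Apply Lemma \ref{lem:semi} and Proposition \ref{prop:rank}.

(2) By openness one example suffices. Choose distinct $\gamma_1,\ldots,\gamma_{B+s}\in k$. If the prescribed degrees are $e_a$, put
\[
F_a=\sum_{i=1}^{B+s}\gamma_i^{a-1}x_{i1}\cdots x_{ie_a}.
\]
A nontrivial combination of members of equal degree has more than $B$ nonzero terms. Each of its polars restricts, on a coordinate subspace, to a sum of the same number of squarefree monomials in disjoint variables. Apply Lemmas \ref{lem:semi} and \ref{lem:monomial}.
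\end{proof}

\section{Annihilators of lattice systems}\label{sec:lattice}

This section treats the system to which the equations over $\FF_p$ will degenerate. It is attached to the Freudenthal--Kuhn triangulation of $\ZZ^n$.

\begin{constr}\label{constr}
For $\nu\in\ZZ^n$ and $e\geq1$, let $J_e(\nu)$ be the multiset of the $e$ points
\[
\Bigl(\Bigl\lfloor\frac{\nu_1+i}{e}\Bigr\rfloor,\ldots,\Bigl\lfloor\frac{\nu_n+i}{e}\Bigr\rfloor\Bigr),\qquad 0\leq i\leq e-1.
\]
They form a chain in a unit cube, and their sum is $\nu$.

Let $\Lambda_m=\{0,\ldots,m\}^n$, and take a vector of variables $x_j$ for each $j\in\Lambda_m$. Given forms $F_a$ of degrees $e_a$, the \emph{lattice system} on $\Lambda_m$ consists of the polars
\[
F_{a,\nu}:=F_{a,J_{e_a}(\nu)},\qquad \nu\in\Lambda_{e_am}.
\]
\end{constr}

Call two distinct points of $\ZZ^n$ \emph{neighbours} if their difference lies in $\pm\{0,1\}^n$. Each point has $\beta=2^{n+1}-2$ neighbours. Put
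\[
Q(j)=\sum_i j_i^2+\sum_{i<l}(j_i-j_l)^2.
\]

\begin{lem}\label{lem:kuhn}
\begin{enumerate}
\item Among the multisets $J$ of $e$ points of $\ZZ^n$ with sum $\nu$, the quantity $\sum_{j\in J}Q(j)$ is minimal exactly for $J=J_e(\nu)$.
\item A given point $j$ belongs to $J_e(\nu)$ for at most $(n+1)e^n$ values of $\nu$. Its multiplicities in these multisets add up to $e^{n+1}$, and their other elements are neighbours of $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Integers with a given sum have minimal sum of squares exactly when they differ by at most $1$. The values of each of the linear forms $j_i$ and $j_i-j_l$ on $J_e(\nu)$ have this property. So $J_e(\nu)$ is a minimizer, and every minimizer $J$ has the same property.

The $i$-th coordinate then takes the value $\lfloor\nu_i/e\rfloor+1$ on a subset $S_i$ of $J$ of prescribed size, and the value $\lfloor\nu_i/e\rfloor$ elsewhere. The condition on $j_i-j_l$ says that one of $S_i$, $S_l$ contains the other. This determines $J$.

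(2) For each $i$, the set of $\nu$ for which the $i$-th point equals $j$ is a cube with $e^n$ elements. This gives the sum of the multiplicities. Consecutive cubes differ by a translation by $(1,\ldots,1)$, so their union has at most $e^n+(e-1)ne^{n-1}$ elements. The last claim holds because $J_e(\nu)$ is a chain in a unit cube.
\end{proof}

\begin{prop}\label{prop:lattice}
Put $C=\sum e_a^{n+1}$, and assume that $(F_a)$ has level at least $c_nC$. Let $m\geq2$, and let $g$ be a nonzero homogeneous element of the truncated ring in the variables $(x_j)_{j\in\Lambda_m}$. If $g$ is killed by the lattice system, then
\[
\deg g\geq C(p-1)(m-1)^n.
\]
\end{prop}

\begin{proof}
The lattice system is multihomogeneous. So we may assume that $g$ has a definite degree $\delta_j$ in each $x_j$. Put $\gamma=C(p-1)$, and call the points of $\{1,\ldots,m-1\}^n$ interior. We claim that for every interior $j$,
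\begin{equation}\label{eq:dichotomy}
\delta_j\geq\gamma\qquad\text{or}\qquad \delta_j+\sum_{i\text{ neighbour of }j}\delta_i>2\beta\gamma.
\end{equation}

Suppose the second alternative fails. Let $\mathcal{F}$ be the family of those $F_{a,\nu}$ that involve $x_j$. Its members involve only $x_j$ and the neighbouring vectors. Expand $g$ in the remaining variables, and let $g'$ be a nonzero coefficient. Then $g'$ is killed by $\mathcal{F}$ and has degree at most $2\beta\gamma$.

By Lemma \ref{lem:level}, every nontrivial homogeneous combination of members of $\mathcal{F}$ has $h\geq c_n\gamma$. By Lemma \ref{lem:kuhn}, the sum $\sigma$ of their degrees is at most $(n+1)C$. Since $p+1\leq3(p-1)$,
\[
\deg g'+(p+1)\sigma\leq\bigl(2\beta+3(n+1)\bigr)\gamma\leq c_n\gamma.
\]
Proposition \ref{prop:dade} shows that $g'$ is a multiple of $\prod_{G\in\mathcal{F}}G^{p-1}$. By Lemma \ref{lem:kuhn}, this product has degree $\gamma$ in $x_j$. This proves \eqref{eq:dichotomy}.

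Now place the charge $\delta_i$ at each $i\in\Lambda_m$. Let every $i$ with $\delta_i>\gamma$ send $(\delta_i-\gamma)/\beta$ to each of its neighbours in $\Lambda_m$. All charges remain nonnegative, and a point with $\delta_j\geq\gamma$ keeps at least $\gamma$. By \eqref{eq:dichotomy}, an interior point with $\delta_j<\gamma$ receives at least
\[
\frac{(2\beta\gamma-\delta_j)-\beta\gamma}{\beta}\geq\gamma-\delta_j.
\]
So each of the $(m-1)^n$ interior points ends with charge at least $\gamma$. The total charge is $\deg g$.
\end{proof}

\section{Rational points on affine varieties}\label{sec:affine}

Since $s\leq C$, Theorem \ref{thm:affine} follows from Corollary \ref{cor:level}, with $B=c_nC$, and the next statement.

\begin{thm}\label{thm:main}
Let $P_1,\ldots,P_s\in K[x_1,\ldots,x_N]$ have degrees $e_a\geq1$ and leading forms $F_a$. Put $C=\sum e_a^{n+1}$. If $(F_a)$ has level at least $c_nC$, then the $P_a$ have a common zero in $K^N$.
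\end{thm}

We may replace $K$ by a finitely generated subfield of transcendence degree $n$ that contains the coefficients. In this section $k=\bar\FF_p$.

\subsection{Elements of bounded height}

Choose a separating transcendence basis $u_1,\ldots,u_n$ of $K$. For a suitable nonzero $\Delta\in\FF_p[u]$, the integral closure $\OO$ of $\FF_p[u,1/\Delta]$ in $K$ is finite \'etale over this ring and contains the coefficients of the $P_a$. By Lemma \ref{lem:level}, we may also assume that the specialization of $(F_a)$ under every homomorphism $\OO\to k$ has level at least $c_nC$.

There are monic irreducible polynomials $\phi_1,\ldots,\phi_n$ over $\FF_p$ such that $\Delta$ vanishes at no tuple of their roots. Indeed, choose $\phi_1(u_1)$ not dividing $\Delta$, replace $\Delta$ by its resultant with $\phi_1(u_1)$, and repeat.

Put $t_i=\phi_i(u_i)$, and let $T$ be the local ring of $\FF_p[t_1,\ldots,t_n]$ at the origin. The ring $\FF_p[u]\otimes_{\FF_p[t]}T$ is finite free over $T$, and $\Delta$ is a unit in it. Hence $\OO'=\OO\otimes_{\FF_p[t]}T$ is finite free over $T$, of some rank $\rho$. Its fibre $\kappa=\OO'/(t_1,\ldots,t_n)$ is an \'etale $\FF_p$-algebra.

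Let $\Omega$ be the $\FF_p$-span of a $T$-basis of $\OO'$. Reduction identifies $\Omega$ with $\kappa$ as a vector space. Every element of $\OO'$ has a unique formal expansion $\sum\omega_\nu t^\nu$ with $\omega_\nu\in\Omega$. Define
\[
U_m=\bigoplus_{j\in\Lambda_m}\Omega\,t^j\subset K,\qquad \dim_{\FF_p}U_m=\rho(m+1)^n.
\]

\subsection{The degree of the indicator function}

The \emph{degree} of an $\FF_p$-valued function on a finite-dimensional $\FF_p$-vector space is the least degree of a polynomial that represents it. The graded ring associated to this filtration is the truncated ring over $\FF_p$.

\begin{lem}\label{lem:lower}
For $m\geq2$, the indicator function $\chi'$ of the set of common zeros of the $F_a$ in $U_m^N$ has degree at least $\rho C(p-1)(m-1)^n$.
\end{lem}

\begin{proof}
As $\chi'(0)=1$, the function $\chi'$ has a nonzero leading term $g$ in the truncated ring. Write a point of $U_m^N$ as $x=\sum x_jt^j$ with $x_j\in\Omega^N$. Let $\Phi_{a,\nu}(x)\in\kappa$ be the coefficient of $t^\nu$ in $F_a(x)$. Its coordinates are forms of degree $e_a$ over $\FF_p$. Their products with $\chi'$ vanish as functions, so they kill $g$.

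We have
\[
F_a(x)=\sum_J t^{\Sigma J}F_{a,J}\bigl((x_j)_j\bigr),
\]
where $J$ runs over the multisets of $e_a$ points of $\Lambda_m$, and $\Sigma J$ is the sum of the points. The component of $\Phi_{a,\nu}$ of multidegree $J$ is therefore zero unless $\Sigma J\leq\nu$ in every coordinate. If $\Sigma J=\nu$, it is the reduction of $F_{a,J}$ to $\kappa$.

Extend scalars to $k$. Then $\kappa\otimes k=\prod_\iota k$, where $\iota$ runs over the $\rho$ homomorphisms $\kappa\to k$. Each $x_j$ splits into vectors $x_j^\iota$ of $N$ variables, and $\Phi_{a,\nu}$ splits into forms $\Phi_{a,\nu}^\iota$.

Give the variables in $x_j^\iota$ the weight $L(j_1+\cdots+j_n)-Q(j)$, where $L$ is large in terms of $m$ and the degrees. Let $\nu\in\Lambda_{e_am}$. By Lemma \ref{lem:kuhn}, the unique multiset of highest weight with $\Sigma J\leq\nu$ is $J_{e_a}(\nu)$. So the part of $\Phi^\iota_{a,\nu}$ of highest weight is the member $F^\iota_{a,\nu}$ of the lattice system of $(F_a^\iota)$, in the variables $(x_j^\iota)_j$.

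The part of $g$ of highest weight is thus killed by $\rho$ lattice systems in disjoint sets of variables. So is each of its multihomogeneous components. Take a nonzero component and fix $\iota$. Expand it in the variables that do not belong to $\iota$, and apply Proposition \ref{prop:lattice} to a nonzero coefficient. This shows that its degree in $(x_j^\iota)_j$ is at least $C(p-1)(m-1)^n$. Summing over $\iota$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tilde P_a(x_0,\ldots,x_N)$ be the homogenization of $P_a$. Let $\chi$ be the indicator function of the common zeros of the $\tilde P_a$ in $U_m^{N+1}$.

There are finitely many products of a coefficient of $\tilde P_a$ with $e_a$ elements of $\Omega$. They all lie in $\psi^{-1}U_{m_0}$, for some $m_0$ and some nonzero $\psi\in\FF_p[t]$. Hence $\tilde P_a$ maps $U_m^{N+1}$ into $\psi^{-1}U_{e_am+m_0}$. Its vanishing is then the vanishing of $\rho(e_am+m_0+1)^n$ forms $\Phi$ of degree $e_a$ over $\FF_p$. As $\chi$ is the product of all the functions $1-\Phi^{p-1}$,
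\[
\deg\chi\leq\rho(p-1)\sum_a e_a(e_am+m_0+1)^n=\rho(p-1)\bigl(C+o(1)\bigr)m^n.
\]

Suppose that the $P_a$ have no common zero in $K^N$. Then every common zero of the $\tilde P_a$ has $x_0=0$. So $\chi$ is the product of the indicator function of $0\in U_m$ and the function $\chi'(x_1,\ldots,x_N)$ of Lemma \ref{lem:lower}. The two factors involve disjoint variables, and the first has degree $(p-1)\dim U_m$. Therefore
\[
\deg\chi\geq\rho(p-1)\bigl((m+1)^n+C(m-1)^n\bigr)=\rho(p-1)\bigl(C+1+o(1)\bigr)m^n.
\]
For large $m$ this is a contradiction.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $K=\FF_p(t_1,\ldots,t_n)$ with $p>d$. Take a monomial absolute value for which the $|t_i|$ are multiplicatively independent. Lang's form $\sum_{j\in\Lambda_{d-1}}t^j\operatorname{Norm}_{\FF_{p^d}/\FF_p}(x_j)$ has $d^{n+1}$ variables, and its absolute value is at least a positive constant times $\|x\|^d$. So every small perturbation of it is anisotropic. Setting one variable equal to $1$ in a general small perturbation gives a polynomial in $d^{n+1}-1$ variables with nonsingular leading form and no zero.
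\end{rem}

\section{Weak approximation for complete intersections}\label{sec:wa}

Let $X$ be as in Theorem \ref{thm:wa}, defined by forms $f_1,\ldots,f_r$ of degrees $d_i\leq d$. We will construct a polynomial map from $\mathbb{A}^r_K$ to the cone over $X$ whose image contains a given general linear section. For a hypersurface this is the classical parameterization of a plane curve of degree $d$ with a point of multiplicity $d-1$.

\subsection{Expansion along a general linear space}

For a tuple of vectors $y=(y_0,\ldots,y_r)$ and $s=(s_1,\ldots,s_r)$, put $y(s)=y_0+\sum s_ly_l$. Write
\[
f_i\bigl(y(s)+x\bigr)=f_i\bigl(y(s)\bigr)+\sum_{e=1}^{d_i}\ \sum_{|u|\leq d_i-e}s^uF_{i,e,u}(x),
\]
where $F_{i,e,u}$ has degree $e$ in $x$. Let $\mathcal{F}_y$ be the family of the forms $F_{i,e,u}$. It has at most $E$ members.

\begin{lem}\label{lem:general}
In both cases of Theorem \ref{thm:wa}, the family $\mathcal{F}_y$ has level at least $B=c_nEd^{n+1}$ for all $y$ in a nonempty open subscheme of $\mathbb{A}_K^{(r+1)N}$.
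\end{lem}

\begin{proof}
By Lemma \ref{lem:level}, the condition is open on the pair $(f,y)$.

(1) We work over $\bar K$. Let $F$ be a nontrivial combination of forms $f_i$ of equal degree. Since $X$ is smooth, $\nabla F$ vanishes at no nonzero point of the cone over $X$. Hence $\rk F\geq N-r$.

Fix $e$ and a nonzero vector $\lambda=(\lambda_{i,u})$, and put $F_\lambda=\sum\lambda_{i,u}F_{i,e,u}$. We claim that
\[
Z_\lambda=\{(y,x):\nabla_xF_\lambda=0\}
\]
has codimension at least $N-r$. Let $\delta$ be the largest $d_i$ for which some $\lambda_{i,u}$ is nonzero. If $\delta=1$, then $Z_\lambda$ is empty. Otherwise the terms with $d_i=\delta$ give the parts of degree $\delta-1$ of the equations of $Z_\lambda$, and the other terms have lower degree. These parts define a cone $Z'$ with $\dim Z_\lambda\leq\dim Z'$.

For scalars $\alpha_1,\ldots,\alpha_r$, restrict the equations of $Z'$ to the $N$-dimensional subspace $y_0=x=v$, $y_l=\alpha_lv$. They become
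\[
\binom{\delta-1}{e-1}\sum_{d_i=\delta}b_i(\alpha)\nabla f_i(v)=0,\qquad b_i(\alpha)=\sum_u\lambda_{i,u}\binom{\delta-e}{u}\alpha^u.
\]
The binomial and multinomial coefficients here are nonzero since $p>d$. So some $b_i(\alpha)$ is nonzero for a suitable $\alpha$. Then $Z'$ meets the subspace in codimension at least $N-r$. Every component of $Z'$ contains the origin, and the claim follows.

The point $[\lambda]$ varies in a projective space of dimension less than $E$. By the theorem on the dimension of fibres, for general $y$ every $F_\lambda$ has rank at least $N-r-E$. This is at least $2\theta(d-1)B$, so Corollary \ref{cor:level} applies.

(2) Let $y_0,\ldots,y_r$ be the first coordinate vectors, and restrict $x$ to the span of the others. The forms $F_{i,e,u}$ then become the coefficients of $f_i$ as a polynomial in the first $r+1$ variables. By choosing the $f_i$, we can make them arbitrary forms in $N-r-1\geq d(B+E)$ variables. Corollary \ref{cor:level} and Lemma \ref{lem:semi} show that the open set of pairs $(f,y)$ is nonempty. Its image in the space of tuples $f$ is open and defined over $\FF_p$. We take this image as the set of general tuples.
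\end{proof}

\subsection{Approximation of local points}

\begin{lem}\label{lem:param}
Let $y$ be a $K$-point of the open set of Lemma \ref{lem:general}. There is a polynomial map $\varphi:\mathbb{A}^r_K\to\mathbb{A}^N_K$ with $f_i\circ\varphi=0$ for all $i$, such that $\varphi(s)=y(s)$ whenever all $f_i(y(s))$ vanish.
\end{lem}

\begin{proof}
We look for $x_1,\ldots,x_r\in K^N$ such that
\begin{equation}\label{eq:identity}
f_i\Bigl(y(s)+\sum_{j=1}^r\tau_jx_j\Bigr)=f_i\bigl(y(s)\bigr)+\tau_i\qquad(1\leq i\leq r)
\end{equation}
identically in $s$ and $\tau$. Comparing coefficients gives at most $E$ equations in $(x_1,\ldots,x_r)$, of degrees between $1$ and $d$. Each says that a polar of a member of $\mathcal{F}_y$ equals $0$ or $1$. For this system $C\leq Ed^{n+1}$, and by Lemma \ref{lem:level} its leading forms have level at least $c_nEd^{n+1}$. So it has a solution, by Theorem \ref{thm:main}. By \eqref{eq:identity}, the map
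\[
\varphi(s)=y(s)-\sum_{j=1}^r f_j\bigl(y(s)\bigr)\,x_j
\]
has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wa}]
For each $v\in\Sigma$, let $y_{0,v}\in K_v^N$ represent a given point of $X(K_v)$. Since $X$ is smooth, there are vectors $y_{1,v},\ldots,y_{r,v}\in K_v^N$ for which the matrix $\bigl(\nabla f_i(y_{0,v})\cdot y_{l,v}\bigr)_{i,l}$ is invertible.

By the approximation theorem for absolute values, there is a $K$-point $y$ of the open set of Lemma \ref{lem:general} that is as close as we wish to $(y_{0,v},\ldots,y_{r,v})$ for all $v\in\Sigma$. The implicit function theorem gives $s_v\in K_v^r$, close to $0$, with $f_i(y(s_v))=0$ for all $i$.

Let $\varphi$ be as in Lemma \ref{lem:param}. Then $\varphi(s_v)=y(s_v)$ is close to $y_{0,v}$. Finally choose $s\in K^r$ so close to every $s_v$ that $\varphi(s)$ is close to every $\varphi(s_v)$. The vector $\varphi(s)$ represents a point of $X(K)$ that approximates the given points.

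By Lang's theorem $X(K)$ is nonempty, and $K$ has a nontrivial absolute value $v$. As $X$ is smooth and geometrically irreducible, $X(K_v)$ is Zariski dense. By weak approximation, so is $X(K)$.
\end{proof}

\appendix

\section{Dade's lemma in a bounded range of degrees}\label{app}

Dade's lemma \cite{Dade} says that freeness over a truncated ring can be tested on its linear forms. We need a graded version whose hypothesis and conclusion concern only low degrees. The proof adapts the usual argument with Eisenbud's operators \cite{Eisenbud}; compare \cite{Avramov}.

\begin{prop}\label{prop:dade}
Let $G_1,\ldots,G_b$ be forms of positive degrees $e_1,\ldots,e_b$, and put $\sigma=\sum e_a$. Assume that $h(G)\geq D$ for every nontrivial combination $G$ of members of equal degree. If a homogeneous $g\in R$ of degree at most $D-(p+1)\sigma$ is killed by all the $G_a$, then $g$ is a multiple of $\prod G_a^{p-1}$.
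\end{prop}

\begin{proof}
Let $A=k[w_1,\ldots,w_b]/(w_1^p,\ldots,w_b^p)$, with $\deg w_a=e_a$. Let $w_a$ act on $R$ as $G_a$, and put $T_{i,\delta}=\Tor_i^A(k,R)_\delta$. We claim that
\begin{equation}\label{eq:tor}
T_{i,\delta}=0\qquad\text{for } i\geq1 \text{ and } \delta\leq D-p\sigma.
\end{equation}

This implies the proposition. Indeed, a minimal graded free cover $L_0\to R$ is then bijective in degrees at most $D-p\sigma$. The lift of $g$ to $L_0$ is therefore killed by all the $w_a$. So it lies in the socle of $L_0$, which is $(\prod w_a^{p-1})L_0$.

We prove \eqref{eq:tor} by induction on $b$. For $b=1$, the last vector of each short block has degree at least $D$, so all its syzygies have degree greater than $D$.

Let $b\geq2$. Take a graded free resolution $(L,\partial)$ of $R$ over $A$. Lift it to free modules $\tilde L_i$ and homogeneous maps $\tilde\partial$ over $k[w]$, and write
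\[
\tilde\partial^2=\sum_a w_a^p\,t_a.
\]
Each $t_a$ induces maps $T_{i+2,\,\delta+pe_a}\to T_{i,\delta}$. We first show that these are bijective for $i\geq1$ and $\delta\leq D-p\sigma$.

Take $a=1$. Let $A'\subset A$ be generated by $w_2,\ldots,w_b$, and let $S=A'[w_1]$ be the polynomial ring over $A'$. Over $S$ we have $\tilde\partial^2=w_1^pt_1$. The modules $\tilde L_i\oplus\tilde L_{i-1}(-pe_1)$, with differential
\[
(x,y)\mapsto(\tilde\partial x+w_1^py,\ -t_1x-\tilde\partial y),
\]
form a free resolution of $R$ over $S$, since the projection to $L$ has acyclic kernel. Tensoring with $k$ gives exact sequences
\[
\Tor^S_{i+2}(k,R)_{\delta+pe_1}\to T_{i+2,\,\delta+pe_1}\xrightarrow{\,t_1\,}T_{i,\delta}\to\Tor^S_{i+1}(k,R)_{\delta+pe_1}.
\]
There are also exact sequences
\[
\Tor_j^{A'}(k,R)\to\Tor_j^S(k,R)\to\Tor_{j-1}^{A'}(k,R)(-e_1).
\]
By induction, $\Tor_j^S(k,R)$ thus vanishes for $j\geq2$ in degrees at most $D-p(\sigma-e_1)$. This proves the bijectivity. The same argument applies to every $a$.

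Now fix $i\geq1$ and $\delta\leq D-p\sigma$. We may assume $e_1\leq e_2$. If $e_1<e_2$, then $t_1$ and $t_2$ give
\[
T_{i,\delta}\cong T_{i+2,\,\delta+pe_1}\cong T_{i,\,\delta-p(e_2-e_1)}.
\]
Iterating, we reach a negative degree, so $T_{i,\delta}=0$.

If $e_1=e_2$, replace $w_2$ by $w_2-\lambda w_1$, where $\lambda\in k$. The hypothesis is unchanged, and $t_1$ is replaced by $t_1+\lambda^pt_2$. So $t_2$ and all the maps $t_1+\lambda^pt_2$ are bijections onto $T_{i,\delta}$. The endomorphism $t_1t_2^{-1}$ of this finite-dimensional space then has no eigenvalue in the algebraically closed field $k$. Hence $T_{i,\delta}=0$.
\end{proof}

\begin{thebibliography}{BDS24}

\bibitem[Avr89]{Avramov}
L.~L. Avramov, \emph{Modules of finite virtual projective dimension}, Invent. Math. \textbf{96} (1989), 71--101.

\bibitem[BDS24]{BDS}
A.~Bik, J.~Draisma and A.~Snowden, \emph{Two improvements in Brauer's theorem on forms}, preprint (2024).

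\bibitem[BV15]{BV}
T.~Browning and P.~Vishe, \emph{Rational points on cubic hypersurfaces over $\FF_q(t)$}, Geom. Funct. Anal. \textbf{25} (2015), 671--732.

\bibitem[BY25]{BY}
T.~Browning and S.~Yamagishi, \emph{Rational surfaces on low degree hypersurfaces}, arXiv:2508.18938.

\bibitem[CT03]{CT}
J.-L. Colliot-Th\'el\`ene, \emph{Points rationnels sur les fibrations}, Higher dimensional varieties and rational points (Budapest, 2001), Springer, 2003, 171--221.

\bibitem[Dad78]{Dade}
E.~C. Dade, \emph{Endo-permutation modules over $p$-groups, II}, Ann. of Math. (2) \textbf{108} (1978), 317--346.

\bibitem[Eis80]{Eisenbud}
D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem[Fed83]{Fedder}
R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. \textbf{278} (1983), 461--480.

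\bibitem[HL26]{HL}
M.~Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.

\bibitem[HM93]{HM}
C.~Han and P.~Monsky, \emph{Some surprising Hilbert--Kunz functions}, Math. Z. \textbf{214} (1993), 119--135.

\bibitem[Knu09]{Knutson}
A.~Knutson, \emph{Frobenius splitting, point-counting, and degeneration}, arXiv:0911.4941.

\bibitem[Lan52]{Lang}
S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. (2) \textbf{55} (1952), 373--390.

\bibitem[Lee11]{Lee}
S.~A. Lee, \emph{Birch's theorem in function fields}, arXiv:1109.4953.

\bibitem[Mis26]{Mishra}
H.~Mishra, \emph{Morphism spaces on low degree hypersurfaces}, arXiv:2609.20783.

\end{thebibliography}

\end{document}
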